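\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\rank}{rank}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\demo}{\hfill$\blacktriangle$}

\begin{document}

\title[Finite-dimensional decompositions in $\ell_2(X)$]{Finite-dimensional decompositions in $\ell_2(X)$ and a characterization of Hilbert space}
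\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space $X$ is isomorphic to a Hilbert space if, and only if, every separable subspace of $\ell_2(X)$ has a finite-dimensional decomposition. In fact, for every other $X$, the space $\ell_2(X)$ has a reflexive subspace, and also a reflexive quotient, which has the metric approximation property but fails the $\pi$-property. This strengthens the theorem of Mankiewicz and Tomczak-Jaegermann on bases in quotients of subspaces of $\ell_2(X)$. We also find subspaces with the bounded approximation property and without the $\pi$-property in $c_0$ and in $\ell_p$ for $1\leqslant p<2$. The main tool is a family of Lorentz norms, written in block form, which can be found in every non-Hilbertian $\ell_2(X)$.
\end{abstract}

\maketitle
\tableofcontents

\section{{\bf Introduction}}

\subsection{Motivation and goal}
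Let $X$ be a real or complex Banach space and let $\ell_2(X)$ be the space of square summable sequences in $X$. We are interested in the closed subspaces of $\ell_2(X)$, and in whether their identity operators can be approximated by projections.

A Banach space has the {\bf bounded approximation property} (BAP) if its identity is the strong limit of a bounded net of finite rank operators. If these can be taken to be contractions, we speak of the {\bf metric approximation property} (MAP), and if they can be taken to be projections, of the {\bf $\pi$-property}. A sequence of such projections with $P_nP_m=P_{\min\{n,m\}}$ determines a {\bf finite-dimensional decomposition} (FDD). Writing AP for the approximation property, we have
\[
\text{basis}\ \Longrightarrow\ \text{FDD}\ \Longrightarrow\ \pi\text{-property}\ \Longrightarrow\ \text{BAP}\ \Longrightarrow\ \text{AP}.
\]

None of these properties, imposed on all subspaces of $X$ itself, forces $X$ to be {\bf Hilbertian}, that is, isomorphic to a Hilbert space (see Johnson \cite{Jo80}). For $\ell_2(X)$ the two ends of the above chain behave differently. On the one hand, $X$ is Hilbertian provided
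$\bullet$ every quotient of every subspace of $\ell_2(X)$ has a basis (Mankiewicz and Tomczak-Jaegermann \cite{MT94}); or
$\bullet$ every subspace of $\ell_2(X)$ has an unconditional basis, or just local unconditional structure (Komorowski and Tomczak-Jaegermann \cite{KT02}; see also \cite{An04}).
On the other hand, put
\[
d_n(X)\coloneqq\sup\{d(E,\ell_2^{\dim E})\colon E\subset X,\ \dim E\leqslant n\},
\]
where $d$ is the Banach--Mazur distance. Johnson and Szankowski \cite{JSz12} proved that a space has the AP if these numbers grow slowly enough. Thus all subspaces of a non-Hilbertian $\ell_2(X)$ may have the AP.

Neither line of work reaches the middle of the chain. Szankowski's subspaces without the AP \cite{Sza78} are available only when $X$ fails some type $p<2$ or some cotype $q>2$. The method of Szarek \cite{Sz87}, on which \cite{MT94} builds, takes an $\ell_2$-sum of badly behaved finite-dimensional spaces, and such a sum always has an FDD. A space with the BAP and without the $\pi$-property is attributed in the literature to an unpublished manuscript of Read (see \cite{Ca01}; we have not seen the manuscript), but a single example says nothing about a prescribed $\ell_2(X)$. This leaves the following

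\begin{question}\label{question}
Suppose that every separable subspace of $\ell_2(X)$ has a finite-dimensional decomposition. Must $X$ be Hilbertian?
\end{question}

Our goal is to show that it must.

\subsection{Results}
The answer to Question~\ref{question} comes in a stronger form (see Theorem~\ref{thm:main} and Corollary~\ref{cor:char}).

\medskip\noindent{\bf Synopsis 1. Characterization of Hilbert space.}
{\it Let $X$ be non-Hilbertian. Then $\ell_2(X)$ has a separable reflexive subspace, and also a separable reflexive quotient, which has the MAP and fails the $\pi$-property.}
\medskip

This improves on \cite{MT94} in two ways. Bases are replaced by the $\pi$-property, and quotients of subspaces are replaced by subspaces alone, or by quotients alone. In view of \cite{JSz12}, one cannot go further and ask for a subspace without the BAP (see Remark~\ref{rem:sharp}).

The construction can be carried over to classical sequence spaces (see Theorem~\ref{thm:lp}).

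\medskip\noindent{\bf Synopsis 2. Classical spaces.}
{\it Each of the spaces $c_0$ and $\ell_p$, where $1\leqslant p<2$, has a subspace which has the BAP and fails the $\pi$-property.}

\subsection{Overview of the key ideas}
We cut the decreasing rearrangement of a vector into long geometric blocks and let a weight pass slowly from a value $a$ to a value $b$ along these blocks. The resulting Lorentz norm behaves like a Hilbertian one on any few vectors. Still, its square is $a$ times the squared Euclidean norm on sparse vectors, and about $b$ times that on long random sums. In Section~\ref{sec:lorentz} we find such norms in every non-Hilbertian $\ell_2(X)$, with $b/a$ either as large or as small as we wish.

In Section~\ref{sec:construction} we apply a sequence of these norms, living at separated scales, to linear expressions $A_jv$ in a vector $v$. A random sum of the right length sees essentially one of them, so every bounded operator almost preserves each kernel $\ker A_j$. The kernels encode the action of $SL_3(\mathbb Z)$ on a chain of finite projective planes. Property (T) then makes every bounded operator almost scalar on each plane, and the scalars change slowly along the chain. For a projection they are close to $0$ or to $1$, so they cannot travel from $1$ to $0$. A finite rank approximation of the identity needs precisely this.

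\begin{remark}[Borrowed ideas]
Slowly varying normalized traces go back to Enflo \cite{En73}. Forcing operators to respect kernels by means of incomparable norms is the method of \cite{JLS80}, \cite{Ke81} and \cite{KT02}. Making the remote part of a space Euclidean in small dimensions is a device of \cite{Sz87} and \cite{MT94}. Embeddings by sums of rarely non-zero independent variables are classical (see \cite{BD69}, \cite{Ro70} and \cite{JMST79}). Finally, representations of a Kazhdan group whose dimensions have bounded ratios also appear in Ozawa's work on quasidiagonality \cite{Oz26}.
\demo
\end{remark}

\section{{\bf Toolbox}}

\subsection{Notation and terminology}
The scalar field is denoted by $\K$. For a finite set $\Lambda$ and $x\in\K^\Lambda$, we write $|x|$ for the Euclidean norm and $e_u$ for the unit vectors. Operator norms on $\K^\Lambda$ refer to $|\cdot|$. The symbol $\Av_{u\in F}$ stands for the arithmetic mean over $F$. The relations $\lesssim$ and $\approx$ always involve absolute constants. The letters $\eps_l$ and $g_l$ denote independent random signs and independent standard $\K$-valued Gaussian variables.

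We freely use the Khintchine--Kahane inequality, as well as Grothendieck's theorem that if a reflexive space has the AP, then both it and its dual have the MAP (see Section~1.e in each volume of \cite{LT}).

\subsection{Two classical theorems}

\begin{known}[Kwapie\'n \cite{Kw72}]\label{thm:kwapien}
A Banach space $X$ is Hilbertian if, and only if, the ratios $\E\norm{\sum g_ix_i}^2/\sum\norm{x_i}^2$, taken over non-zero finite families in $X$, are bounded above and bounded away from zero.
\end{known}

The group $SL_3(\mathbb Z)$ is generated by an elementary matrix $\gamma_1$ and a cyclic permutation matrix $\gamma_2$. We use its property (T) in the following form (see \cite{BHV08}).

\begin{known}[Kazhdan]\label{thm:kazhdan}
There is $\kappa<1$ such that, in every orthogonal or unitary representation of $SL_3(\mathbb Z)$, the operator
$\Phi=\frac12I+\frac18(\gamma_1+\gamma_1^{-1}+\gamma_2+\gamma_2^{-1})$
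has norm at most $\kappa$ on the orthogonal complement of the invariant vectors.
\end{known}

\subsection{Sums of independent variables}\label{sub:prob}
Fix vectors $x_1,\dots,x_d$ in a Banach space. Let $\theta$ be uniformly distributed on $\{\pm1\}$ in the real case and on the fourth roots of unity in the complex case. Let $\iota$ be an independent uniform element of $\{1,\dots,d\}$. Put
\[
\zeta\coloneqq\sqrt d\,\theta x_\iota\qquad\text{and}\qquad G\coloneqq\sum_{i=1}^d g_ix_i .
\]
For each scalar $c$, the vectors $c\zeta$ and $|c|G$ have the same covariance over $\mathbb R$.

\begin{lemma}\label{lem:clt}
Let $1\leqslant p\leqslant2$. Consider finite sums $S=\sum c_i\delta_i\zeta_i$, where $c_i\in\K$, the $\delta_i$ are $\{0,1\}$-valued, the $\zeta_i$ are copies of $\zeta$, all variables are independent, and $s^2\coloneqq\sum|c_i|^2\E\delta_i\leqslant1$. Then $\E\norm S^p-s^p\E\norm G^p\to0$, uniformly over such sums, as $\max|c_i|\to0$.
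\end{lemma}

\begin{proof}
Take a sequence of such sums with $\max|c_i|\to0$ and $s\to s_0$. By Lindeberg's theorem it converges in distribution to $s_0G$. Its fourth moments are bounded, so the $p$-th moments converge too.
\end{proof}

The next lemma is a special case of an inequality of Johnson and Schechtman \cite{JSc89}. It is needed only for subspaces of $\ell_p$.

\begin{lemma}\label{lem:split}
Let $1\leqslant p\leqslant 2$, let $F_1,\dots,F_k$ be independent copies of a bounded variable $F\geqslant0$, and put $c^p=\E(\frac1k\sum F_l^2)^{p/2}$. Then, for some $t\geqslant0$,
\[
\E F^2{\bf 1}_{F\leqslant t}\lesssim c^2\qquad\text{and}\qquad \E F^p{\bf 1}_{F>t}\lesssim k^{p/2-1}c^p .
\]
\end{lemma}

\begin{proof}
If $\mathbb P(F>0)\leqslant1/k$, take $t=0$. Otherwise choose $t>0$ so that $\sum_l\min\{F_l^2/t^2,1\}$ has mean $1$. This sum has second moment at most $2$, so it is at least $1/2$ with probability at least $1/8$. Hence $\E F^2{\bf 1}_{F\leqslant t}\leqslant t^2/k\lesssim c^2$. In both cases $\mathbb P(F>t)\leqslant1/k$. Integrating over the event that exactly one $F_l$ exceeds $t$, we get $k^{p/2}c^p\geqslant e^{-1}k\,\E F^p{\bf 1}_{F>t}$.
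\end{proof}

\subsection{An obstruction to the $\pi$-property}

\begin{lemma}\label{lem:obstruction}
Let $Y$ be a Banach space and let $\tau_n$ be linear functionals on the bounded operators on $Y$, continuous in the weak operator topology. Suppose that $\tau_n(I)=1$, that $\tau_n(T)\to0$ for each $T$ of finite rank, and that
\[
\sup_{\norm T\leqslant1}\bigl(|\tau_n(T^2)-\tau_n(T)^2|+|\tau_{n+1}(T)-\tau_n(T)|\bigr)\longrightarrow0 .
\]
Then no bounded net of finite rank projections converges to $I$ in the weak operator topology. In particular, $Y$ fails the $\pi$-property, and so does $Y^*$ if $Y$ is reflexive.
\end{lemma}

\begin{proof}
Suppose that such a net exists. There is $m$ such that each of its members $P$ satisfies
\[
|\tau_n(P)(1-\tau_n(P))|<\tfrac1{10}\quad\text{and}\quad|\tau_{n+1}(P)-\tau_n(P)|<\tfrac1{10}\qquad\text{for } n\geqslant m.
\]
By the first inequality, $\tau_n(P)$ lies within $1/5$ of $0$ or of $1$. Choose $P$ with $|\tau_m(P)-1|<1/5$. By the second inequality, $|\tau_n(P)-1|<1/5$ for all $n\geqslant m$. This contradicts $\tau_n(P)\to0$. The assertion about $Y^*$ follows by taking adjoints.
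\end{proof}

\section{{\bf Lorentz norms in block form}}\label{sec:lorentz}

\subsection{Blocking the rearrangement}
Let $\Lambda$ be a finite set. For $x\in\K^\Lambda$, let $\mu_m(x)$ be the sum of the $m$ largest numbers among $|x(u)|^2$ (of all of them if $m\geqslant\#\Lambda$).

\begin{definition}[Slow Lorentz functionals]
Given $a,b>0$ and integers $L,R\geqslant2$, put $m_l\coloneqq R^{2l}$ and
\[
\nu(x)\coloneqq\frac1L\sum_{l=1}^L\mu_{m_l}(x),\qquad Q(x)\coloneqq a\,\nu(x)+b\bigl(|x|^2-\nu(x)\bigr).
\]
A statement holds {\bf for large $L$ and $R$} if it holds for all $L\geqslant L_0$ and $R\geqslant R_0(L)$, with bounds independent of $\Lambda$.
\end{definition}

Both $\mu_m^{1/2}$ and $\nu^{1/2}$ are symmetric lattice norms. We have $\max_u|x(u)|^2\leqslant\nu(x)\leqslant|x|^2$, and $\nu(x)=|x|^2$ if $x$ has at most two non-zero coordinates. The functional $Q$ is a weighted sum of the squares of the decreasing rearrangement of $x$, with weights between $a$ and $b$. In particular, it is monotone in the moduli of the coordinates. Everything in this section rests on the telescoping estimate
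\begin{equation}\label{eq:telescope}
\frac1L\sum_{l=1}^L\bigl(\mu_{m_{l+1}}(x)-\mu_{m_l}(x)\bigr)\leqslant\frac{|x|^2}{L}.
\end{equation}

\begin{lemma}[Short sums]\label{lem:short}
Fix $a,b$ and $k$. For large $L$ and $R$, all $x_1,\dots,x_k\in\K^\Lambda$ satisfy
\[
\frac12\sum_{i=1}^kQ(x_i)\leqslant\E\, Q\Bigl(\sum_{i=1}^k\eps_ix_i\Bigr)\leqslant2\sum_{i=1}^kQ(x_i).
\]
\end{lemma}

\begin{proof}
Let $R^2\geqslant k$, $S=\sum\eps_ix_i$ and $s=\sum|x_i|^2=\E|S|^2$. The $m_l$ largest coordinates of the vectors $x_i$ occupy at most $km_l\leqslant m_{l+1}$ places altogether. Restricting $S$ to these places gives
\[
\E\mu_{m_{l+1}}(S)\geqslant\sum_i\mu_{m_l}(x_i).
\]
Next, let $x_i'$ consist of the $m_{l+1}$ largest coordinates of $x_i$. The other coordinates have modulus at most $|x_i|/\sqrt{m_{l+1}}$, so
$\mu_{m_l}(S)^{1/2}\leqslant|\sum\eps_ix_i'|+\sqrt{ks}/R$. Therefore
\[
\E\mu_{m_l}(S)\leqslant\sum_i\mu_{m_{l+1}}(x_i)+3s\sqrt k/R .
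\]
Averaging both inequalities over $l$ and using \eqref{eq:telescope}, we get
\[
\Bigl|\E Q(S)-\sum_iQ(x_i)\Bigr|=|a-b|\,\Bigl|\E\nu(S)-\sum_i\nu(x_i)\Bigr|\leqslant|a-b|\Bigl(\frac1L+\frac{3\sqrt k}R\Bigr)s .
\]
It remains to note that $\sum Q(x_i)\geqslant\min\{a,b\}s$.
\end{proof}

For a finite set $F$, let $u_1,u_2,\dots$ be independent uniform elements of $F$, independent of the signs, and put
\begin{equation}\label{eq:xi}
\xi_k\coloneqq k^{-1/2}\sum_{l=1}^k\eps_le_{u_l}\in\K^F .
\end{equation}

\begin{lemma}[Long sums]\label{lem:long}
Let $B\colon\K^F\to\K^\Lambda$ be linear and let $k\leqslant\#F$. Then
\[
\E|B\xi_k|^2=\Av_{u\in F}|Be_u|^2\qquad\text{and}\qquad\E\mu_m(B\xi_k)\leqslant2\sqrt{m/k}\,\norm B^2 .
\]
\end{lemma}

\begin{proof}
The equality follows from orthogonality of the signs. All rows and columns of $B$ have length at most $\norm B$. Expanding the fourth power, we have
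\[
\E\norm{B\xi_k}_{\ell_4}^4\leqslant\sum_{v\in\Lambda}\Bigl(\frac1k\Av_u|B_{vu}|^4+3\bigl(\Av_u|B_{vu}|^2\bigr)^2\Bigr)\leqslant\Bigl(\frac1k+\frac3{\#F}\Bigr)\norm B^4 .
\]
Now use $\mu_m(x)\leqslant\sqrt m\,\norm x_{\ell_4}^2$.
\end{proof}

\subsection{Embeddings}

\begin{proposition}[Lorentz norms inside $\ell_2(X)$]\label{prop:embed}
Let $X$ be non-Hilbertian. Then the following holds either for all $0<a\leqslant b$ (the {\bf increasing case}) or for all $0<b\leqslant a$ (the {\bf decreasing case}). For large $L$ and $R$, and for every finite $\Lambda$, there is a linear map $U\colon\K^\Lambda\to\ell_2(X)$ with
\[
\tfrac16Q(x)\leqslant\norm{Ux}^2\leqslant6Q(x).
\]
\end{proposition}

\begin{proof}
For each $d$, the ratio from Theorem~\ref{thm:kwapien} is continuous on the connected set $X^d\setminus\{0\}$ and takes the value $1$. So, as $d$ varies, it takes all values in $[1,\infty)$ or all values in $(0,1]$. This determines the case. After scaling, we have $x_1,\dots,x_d$ for which the vectors of Section~\ref{sub:prob} satisfy
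\[
\E\norm\zeta^2=a\qquad\text{and}\qquad\E\norm G^2=b .
\]
Choose a Hilbertian norm $\norm\cdot_0\geqslant\norm\cdot$ on their span and put $D=\E\norm\zeta_0^2=\E\norm G_0^2$. Then $a,b\leqslant D$.

Let $t_l=R^{2l+1}$, so that $m_l/t_l=t_l/m_{l+1}=1/R$. Define
\begin{equation}\label{eq:Sl}
S_l(x)\coloneqq\sqrt{t_l}\sum_{u\in\Lambda}x(u)\delta_{l,u}\zeta_{l,u},\qquad\varphi_l(x)\coloneqq\E\norm{S_l(x)}^2 .
\end{equation}
Here the $\zeta_{l,u}$ are copies of $\zeta$, the $\delta_{l,u}\in\{0,1\}$ have mean $1/t_l$, and all are independent. The probability space can be taken finite. Thus $Ux=L^{-1/2}(S_l(x))_{l=1}^L$ may be regarded as an element of $\ell_2(X)$, and $\norm{Ux}^2=\frac1L\sum\varphi_l(x)$.

Let $|x|=1$. Write $x=x_l'+x_l^\circ+x_l''$, where $x_l'$ consists of the $m_l$ largest coordinates and $x_l'+x_l^\circ$ of the $m_{l+1}$ largest ones. We estimate the three blocks in turn.

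{\bf The head.} Conditionally on the $\delta_{l,u}$, the mean of $\norm{S_l(x_l')}^2$ lies between $0$ and $Dt_l\sum|x_l'(u)|^2\delta_{l,u}$. It equals $at_l\sum|x_l'(u)|^2\delta_{l,u}$ unless at least two of the $\delta_{l,u}$ on the support of $x_l'$ are non-zero. Summing over $u\neq v$ in this support, we get
\[
\bigl|\varphi_l(x_l')-a|x_l'|^2\bigr|\leqslant Dt_l\sum_{u\neq v}|x_l'(u)|^2\,\E\delta_{l,u}\delta_{l,v}\leqslant D/R .
\]

{\bf The middle.} Since $\varphi_l\leqslant D|\cdot|^2$, we have $\bigl|\varphi_l(x_l^\circ)-b|x_l^\circ|^2\bigr|\leqslant D|x_l^\circ|^2$. By \eqref{eq:telescope}, the average of this error over $l$ is at most $D/L$.

{\bf The tail.} We have $t_l|x_l''(u)|^2\leqslant1/R$. By Lemma~\ref{lem:clt}, $\varphi_l(x_l'')-b|x_l''|^2\to0$ as $R\to\infty$, uniformly in $x$, $l$ and $\Lambda$.

Put $\Sigma_l=\varphi_l(x_l')+\varphi_l(x_l^\circ)+\varphi_l(x_l'')$. For large $L$ and $R$ we obtain
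\[
\Bigl|\frac1L\sum_l\Sigma_l-Q(x)\Bigr|\leqslant\tfrac12\min\{a,b\}\leqslant\tfrac12Q(x).
\]
Finally, the three parts of $S_l(x)$ are independent and symmetric, so $\frac13\Sigma_l\leqslant\varphi_l(x)\leqslant3\Sigma_l$.
\end{proof}

\begin{proposition}[Lorentz norms inside $\ell_p$]\label{prop:embedp}
Let $1\leqslant p<2$ and $0<a\leqslant b$. For large $L$ and $R$, and for every finite $\Lambda$, there is a linear map $U\colon\K^\Lambda\to\ell_p$ with $\norm{Ux}^2\approx Q(x)$.
\end{proposition}

\begin{proof}
Use \eqref{eq:Sl} with the scalar variable $\zeta=\theta$ and put $S(x)=L^{-1/2}\sum_lS_l(x)$. Split a unit vector $x$ as above. The variable $S_l(x_l')$ is non-zero with probability at most $1/R$, so $\norm{S_l(x_l')}_{L_p}\leqslant R^{1/2-1/p}$. The middle blocks contribute at most $L^{-1/2}$ to $S(x)$ in the $L_2$-norm. To the tails we apply Lemma~\ref{lem:clt}, with $s^2=\frac1L\sum|x_l''|^2$, which is within $1/L$ of $1-\nu(x)$. Hence, for large $L$ and $R$,
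\[
\Bigl|\norm{S(x)}_{L_p}-\norm{g_1}_{L_p}\sqrt{1-\nu(x)}\Bigr|\leqslant\tfrac12\sqrt{a/b}.
\]
Since $Q(x)=a+(b-a)(1-\nu(x))$, the map
\[
Ux=\Bigl(\sqrt a\sum_ux(u)\eps_u,\ \sqrt{b-a}\,S(x)\Bigr)\in L_p\oplus_pL_p
\]
has the required property. The probability space is again finite.
\end{proof}

\section{{\bf Subspaces and quotients of $\ell_2(X)$}}\label{sec:construction}

\subsection{The construction}\label{sub:construction}
Let $X$ be non-Hilbertian and fix one of the cases of Proposition~\ref{prop:embed} that holds for $X$.

\smallskip{\bf Scales.} Put $w_j=2^{j^2}$ in the increasing case and $w_j=2^{-j^2}$ in the decreasing case. For $j\geqslant1$ let
\[
a_j\coloneqq w_j,\qquad b_j\coloneqq w_{j+12},\qquad h_j\coloneqq\max\{a_j,b_j\}.
\]
Since $(j+23)^2-(j-11)^2=68j+408$, we have
\begin{equation}\label{eq:ratio}
h_i\lesssim2^{68j}\min\{a_j,b_j\}\qquad\text{whenever }|i-j|\leqslant11 .
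\end{equation}
We choose integers $k_j,L_j,R_j$ by induction, writing $\overline m_j=R_j^{2L_j}$. First take $k_j\geqslant2^{70j^2}$, larger than all $k_i$ and $\overline m_i$ with $i<j$, such that
\begin{equation}\label{eq:k}
\sum_{i<j}\frac{|a_i-b_i|}{\min\{a_i,b_i\}}\sqrt{\overline m_i/k_j}\leqslant2^{-70j}.
\end{equation}
Then take $L_j$ and $R_j\geqslant k_j$ so large that Lemma~\ref{lem:short} with $k=k_j$ and Proposition~\ref{prop:embed} apply to $(a_j,b_j)$. Denote the resulting functionals by $\nu_j$ and $Q_j$. Note that
\begin{equation}\label{eq:monotone}
\nu_j\leqslant\mu_{\overline m_j}\leqslant\nu_{j+1}.
\end{equation}

\smallskip{\bf Levels.} Let $q_n$ be the $n$-th prime and let $\Gamma_n$, the {\bf $n$-th level}, be the set of points of the projective plane over $\mathbb F_{q_n}$. By Bertrand's postulate, $\#\Gamma_n<\#\Gamma_{n+1}\leqslant4\#\Gamma_n$. Fix injections $\sigma\colon\Gamma_n\to\Gamma_{n+1}$. For $m\neq n$, the group $SL_3(\mathbb Z)$ maps onto $SL_3(\mathbb F_{q_m})\times SL_3(\mathbb F_{q_n})$. Hence it acts $2$-transitively on $\Gamma_n$ and transitively on $\Gamma_m\times\Gamma_n$.

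Choose $1=n_0<n_1<\dots$ with
\begin{equation}\label{eq:n}
n_r-n_{r-1}\geqslant2^{(6r+12)^2}\qquad\text{and}\qquad\#\Gamma_{n_r}\geqslant k_{6r+1}\sum_{n\leqslant n_{r-1}}\#\Gamma_n .
\end{equation}
Let $\Gamma$ be the disjoint union of the levels with $n\geqslant n_1$. For $r\geqslant1$ put
\[
\Lambda_r\coloneqq\bigsqcup_{n_r\leqslant n\leqslant n_{r+1}}\Gamma_n\qquad\text{and}\qquad J_r\coloneqq\{6r-5,\dots,6r\}.
\]
Thus consecutive sets $\Lambda_r$ share one level. The group acts on $\K^{\Lambda_r}$ by permutation matrices. Define $\sigma_r$ on $\K^{\Lambda_r}$ by $\sigma_re_u=0$ if $u\in\Gamma_{n_{r+1}}$, and $\sigma_re_u=e_{\sigma(u)}$ otherwise.

\smallskip{\bf The norm.} Let $V$ be the space of pairs $v=(x,y)$ of finitely supported functions on $\Gamma$. Write $x_r,y_r$ for the restrictions to $\Lambda_r$. Define $A_{6r-5}v,\dots,A_{6r}v\in\K^{\Lambda_r}$ to be, in this order,
\[
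x_r,\qquad y_r,\qquad x_r-y_r,\qquad x_r-\gamma_1y_r,\qquad x_r-\gamma_2y_r,\qquad x_r-\sigma_ry_r .
\]
For $j\in J_r$, let $U_j$ be the map on $\K^{\Lambda_r}$ given by Proposition~\ref{prop:embed} for $Q_j$, and let $E_j$ be its range.

\begin{definition}[The space $Y$]
Let $Y$ be the completion of $V$ in the norm
\[
\norm v\coloneqq\Bigl(\sum_{j\geqslant1}\norm{U_jA_jv}^2\Bigr)^{1/2}\approx\Bigl(\sum_{j\geqslant1}Q_j(A_jv)\Bigr)^{1/2}.
\]
\end{definition}

The maps $A_j$ extend to $Y$, where the same formula holds. The space $Y$ is a subspace of $(\bigoplus E_j)_{\ell_2}$. So it is separable, reflexive and isometric to a subspace of $\ell_2(X)$.

Let $\psi_r$ be the function on $\Gamma$ which equals $1$ on the levels $n\leqslant n_r$, vanishes on the levels $n\geqslant n_{r+1}$, and is affine in $n$ in between. Put $M_r(x,y)=(\psi_rx,\psi_ry)$.

\begin{lemma}[Cut-offs]\label{lem:bap}
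We have $A_jM_r=A_j$ for $j<6r-5$ and $A_jM_r=0$ for $j>6r$. Moreover,
\[
\norm{U_jA_jM_rv}\lesssim\max_{i\in J_r}\norm{U_iA_iv}\qquad\text{for }j\in J_r .
\]
In consequence, $\norm{M_r}\lesssim1$ and $Y$ has the BAP.
\end{lemma}

\begin{proof}
The first sentence is clear. For the first five indices in $J_r$ we have $A_jM_rv=\psi_rA_jv$, and $Q_j$ is monotone. For $j=6r$ there is the additional term $z=(\psi_r\sigma_r-\sigma_r\psi_r)y_r$. By \eqref{eq:n},
\[
Q_{6r}(z)\leqslant\frac{h_{6r}|y_r|^2}{(n_{r+1}-n_r)^2}\leqslant\min\{a_{6r-4},b_{6r-4}\}|y_r|^2\leqslant Q_{6r-4}(A_{6r-4}v).
\]
Finally, the $M_r$ have finite rank, and $M_rv=v$ for $v\in V$ and large $r$.
\end{proof}

\subsection{Separating the scales}
For $v\in Y$ put
\[
N_j(v)\coloneqq\sum_{i<j}b_i|A_iv|^2+\sum_{i\geqslant j}Q_i(A_iv).
\]
This is what the squared norm of $Y$ becomes when tested on random sums of length $k_j$.

\begin{lemma}[Change of scale]\label{lem:scale}
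Let $\#F\geqslant k_j$ and let $B\colon\K^F\to Y$ be linear. Then
\begin{equation}\label{eq:scale1}
\E\norm{B\xi_{k_j}}^2+2^{-70j}\norm B^2\approx\Av_{u\in F}N_j(Be_u)+2^{-70j}\norm B^2 .
\end{equation}
In consequence, every operator $T$ on $Y$ with $\norm T\leqslant1$ satisfies
\begin{equation}\label{eq:scale2}
\Av_{u\in F}N_j(TBe_u)\lesssim\Av_{u\in F}N_j(Be_u)+2^{-70j}\norm B^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $i\geqslant j$ we have $k_i\geqslant k_j$. Lemma~\ref{lem:short}, applied conditionally on the points $u_l$ in \eqref{eq:xi}, gives
$\E Q_i(A_iB\xi_{k_j})\approx\Av_uQ_i(A_iBe_u)$.
For $i<j$ we use $Q_i=b_i|\cdot|^2+(a_i-b_i)\nu_i$ and Lemma~\ref{lem:long} to get
\[
\bigl|\E Q_i(A_iB\xi_{k_j})-b_i\Av_u|A_iBe_u|^2\bigr|\leqslant2|a_i-b_i|\sqrt{\overline m_i/k_j}\,\norm{A_iB}^2 .
\]
Here $\norm{A_iB}^2\lesssim\norm B^2/\min\{a_i,b_i\}$. Summing over $i$ and using \eqref{eq:k} proves \eqref{eq:scale1}. To get \eqref{eq:scale2}, apply \eqref{eq:scale1} to $TB$ and to $B$.
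\end{proof}

By a {\bf test family} in $\Lambda_r$ we mean a family $(v_u)_{u\in\Gamma_n}$, with $n_r\leqslant n\leqslant n_{r+1}$, of one of the forms
\[
v_u=(0,e_u),\qquad v_u=(e_u,0),\qquad v_u=(We_u,e_u),\ \text{ where }W\in\{I,\gamma_1,\gamma_2,\sigma_r\}.
\]
Each $A_j$ with $j\in J_r$ annihilates one of these six families.

\begin{lemma}[Separation]\label{lem:sep}
Let $(v_u)$ be a test family in $\Lambda_r$, let $j\in J_r$, and let $T,T'$ be operators on $Y$ of norm at most $1$. Then
\[
\Av_u\nu_j(A_jT'Tv_u)\lesssim\Av_u\nu_j(A_jTv_u)+4^{-j}.
\]
\end{lemma}

\begin{proof}
On vectors supported in $\Lambda_r$, only the $A_i$ with $|i-j|\leqslant11$ can be non-zero. By \eqref{eq:ratio}, the map $B$ defined by $Be_u=v_u$ therefore satisfies
\begin{equation}\label{eq:B}
2^{-70j}\norm B^2\lesssim4^{-j}h_j .
\end{equation}
Let $(N^-,N^+)$ be $(N_j,N_{j+1})$ in the increasing case and $(N_{j+1},N_j)$ in the decreasing case. Since $N_j(v)-N_{j+1}(v)=(a_j-b_j)\nu_j(A_jv)$, in both cases
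\begin{equation}\label{eq:pm}
h_j\nu_j(A_jv)\leqslant N^+(v)\leqslant h_j\nu_j(A_jv)+N^-(v)\qquad\text{for }v\in Y .
\end{equation}
We claim that
\begin{equation}\label{eq:quiet}
N^-(v_u)\lesssim4^{-j}h_j .
\end{equation}
Indeed, $A_iv_u$ has at most two non-zero coordinates, so $Q_i(A_iv_u)=a_i|A_iv_u|^2$. Thus $N^-(v_u)$ is a combination of the numbers $|A_iv_u|^2\leqslant4$ with $|i-j|\leqslant11$. In the increasing case the coefficients are at most $w_{j+11}$, while $h_j=w_{j+12}$. In the decreasing case they are at most $w_{j+1}$, while $h_j=w_j$. This proves \eqref{eq:quiet}.

By \eqref{eq:n} we have $\#\Gamma_n\geqslant k_{j+1}$, so \eqref{eq:scale2} applies to both $N^-$ and $N^+$. Its error term, for $B$ or for $TB$, is controlled by \eqref{eq:B}. Hence
\begin{align*}
h_j\Av_u\nu_j(A_jT'Tv_u)
&\lesssim\Av_uN^+(Tv_u)+4^{-j}h_j\quad(\text{by \eqref{eq:pm} and \eqref{eq:scale2}})\\
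&\leqslant h_j\Av_u\nu_j(A_jTv_u)+\Av_uN^-(Tv_u)+4^{-j}h_j\quad(\text{by \eqref{eq:pm}})\\
&\lesssim h_j\Av_u\nu_j(A_jTv_u)+4^{-j}h_j\quad(\text{by \eqref{eq:scale2} and \eqref{eq:quiet}}).\qedhere
\end{align*}
\end{proof}

\subsection{Almost multiplicative traces}
Let $e_u^*$ be the functional $(x,y)\mapsto x(u)$. For an operator $T$ on $Y$ and $n\geqslant n_1$, put
\begin{equation}\label{eq:tau}
\tau_n(T)\coloneqq\Av_{u\in\Gamma_n}e_u^*\bigl(T(e_u,0)\bigr).
\end{equation}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $n_r\leqslant n\leqslant n_{r+1}$ and $j=6r-5$. For operators $T,T'$ on $Y$ of norm at most $1$, we have
\begin{enumerate}
\item[(a)] $|\tau_n(T'T)-\tau_n(T')\tau_n(T)|\lesssim j2^{-j}$;
\item[(b)] $|\tau_{n+1}(T)-\tau_n(T)|\lesssim j2^{-j}$, provided $n<n_{r+1}$;
\item[(c)] $|\tau_n(T)|\lesssim2^{34j}\rank(T)/\#\Gamma_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
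For $x,y\in\K^{\Lambda_r}$, write the restriction of $T(x,y)$ to $\Lambda_r$ as
\[
(T_{11}x+T_{12}y,\ T_{21}x+T_{22}y).
\]
We have $\min\{a_j,b_j\}|T_{11}x|^2\lesssim\norm{(x,0)}^2$, so \eqref{eq:ratio} gives
\begin{equation}\label{eq:apriori}
\norm{T_{11}}\lesssim2^{34j}.
\end{equation}
The trace of a matrix is at most its rank times its norm. This proves (c).

For a matrix $H$ whose columns lie in $\K^{\Lambda_r}$, consider the seminorm
\[
[H]_n\coloneqq\bigl(\Av_{u\in\Gamma_n}\nu_j(He_u)\bigr)^{1/2}.
\]
It dominates $|\Av_{u\in\Gamma_n}H_{uu}|$, and it does not change when $H$ is multiplied on either side by an element of $SL_3(\mathbb Z)$. For $n<n_{r+1}$ we also have
\[
[\sigma_rH]_n\leqslant[H]_n,\qquad[H\sigma_r]_n\leqslant2[H]_{n+1},\qquad[\sigma_r]_n=1 .
\]

{\bf Step 1. Commutation.} Apply Lemma~\ref{lem:sep} with $(T,I)$ in place of $(T',T)$ and use \eqref{eq:monotone}. We see that $\Av_u\nu_j(A_iTv_u)\lesssim4^{-j}$ whenever $i\in J_r$ and $A_i$ annihilates the test family $(v_u)$. The first two families give $[T_{12}]_n,[T_{21}]_n\lesssim2^{-j}$. The remaining ones give
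\[
[T_{11}W+T_{12}-WT_{21}W-WT_{22}]_n\lesssim2^{-j}.
\]
These estimates hold on all levels of $\Lambda_r$. Hence $[T_{11}W-WT_{22}]_n\lesssim2^{-j}$, where for $W=\sigma_r$ we require $n<n_{r+1}$. The case $W=I$ allows us to replace $T_{22}$ by $T_{11}$. So, with the same restriction,
\begin{equation}\label{eq:commute}
[T_{11}W-WT_{11}]_n\lesssim2^{-j}\qquad\text{for }W\in\{\gamma_1,\gamma_2,\sigma_r\}.
\end{equation}

{\bf Step 2. Spectral gap.} Equip the $\Lambda_r\times\Gamma_n$ matrices with the Hilbertian norm $(\Av_{u\in\Gamma_n}|He_u|^2)^{1/2}$. It lies between $[H]_n$ and $\norm H$. The group acts isometrically on this space by conjugation. Let $\Phi$ be the corresponding operator from Theorem~\ref{thm:kazhdan}. It is a contraction both for $[\cdot]_n$ and for the operator norm.

Let $H$ consist of the columns of $T_{11}$ indexed by $\Gamma_n$, and let $H_0=\lim_m\Phi^mH$ be its invariant part. By \eqref{eq:commute}, $[H-\Phi H]_n\lesssim2^{-j}$. Together with \eqref{eq:apriori}, this gives
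\[
[H-H_0]_n\leqslant[H-\Phi^mH]_n+[\Phi^mH-H_0]_n\lesssim m2^{-j}+\kappa^m2^{34j}.
\]
Taking $m=\lceil35j/\log_2(1/\kappa)\rceil$, we get $[H-H_0]_n\lesssim j2^{-j}$.

By the transitivity properties of the action, $H_0=tI+K$, where $t\in\K$, $I$ is the inclusion of $\K^{\Gamma_n}$ into $\K^{\Lambda_r}$, and all columns of $K$ are equal. Testing on a vector with zero sum shows that $|t|\leqslant\norm{H_0}$. So $\norm K\leqslant2\norm{H_0}\lesssim2^{34j}$. Since $\#\Gamma_n\geqslant2^{70j}$,
\[
[K]_n\leqslant|Ke_u|=\norm K/\sqrt{\#\Gamma_n}\lesssim2^{-j}.
\]
Thus $[T_{11}-tI]_n\lesssim j2^{-j}$. In particular, $|\tau_n(T)-t|\lesssim j2^{-j}$, and so
\begin{equation}\label{eq:scalar}
[T_{11}-\tau_n(T)I]_n\lesssim j2^{-j}.
\end{equation}

{\bf Step 3. Conclusion.} For $n<n_{r+1}$ we have
\begin{align*}
|\tau_{n+1}(T)-\tau_n(T)|\leqslant{}&[(\tau_{n+1}(T)I-T_{11})\sigma_r]_n+[T_{11}\sigma_r-\sigma_rT_{11}]_n\\
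&+[\sigma_r(T_{11}-\tau_n(T)I)]_n ,
\end{align*}
so (b) follows from \eqref{eq:commute} and \eqref{eq:scalar}.

For the family $(e_u,0)$, Lemma~\ref{lem:sep} says that
$[(T'T'')_{11}]_n\lesssim[T''_{11}]_n+2^{-j}$
whenever $\norm{T'},\norm{T''}\lesssim1$. Taking $T''=I$ shows that the functional $\tau_n$ has norm $\lesssim1$. We may therefore take $T''=T-\tau_n(T)I$, and then (a) follows from \eqref{eq:scalar}.
\end{proof}

\subsection{The characterization}

\begin{theorem}[Failure of the $\pi$-property in $\ell_2(X)$]\label{thm:main}
Let $X$ be a non-Hilbertian Banach space. Then $\ell_2(X)$ has a separable reflexive subspace with the MAP and without the $\pi$-property. It also has a quotient with the same properties.
\end{theorem}

\begin{proof}
The space $Y$ is reflexive and has the BAP by Lemma~\ref{lem:bap}. So $Y$ and $Y^*$ have the MAP. By Proposition~\ref{prop:rigid}, in which $\#\Gamma_n\geqslant2^{70j}$, the functionals \eqref{eq:tau} satisfy the hypotheses of Lemma~\ref{lem:obstruction}. Hence $Y$ and $Y^*$ fail the $\pi$-property.

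For the quotient, run the construction with $X^*$ in place of $X$. Each $E_j$ is now a finite-dimensional subspace of $\ell_2(X)^*$, so $E_j^*$ is isometrically a quotient of $\ell_2(X)$. Therefore $(\bigoplus E_j^*)_{\ell_2}$ is a quotient of $\ell_2(X)$, and so is its quotient $Y^*$.
\end{proof}

Subspaces and quotients of Hilbertian spaces are Hilbertian. This gives the answer to Question~\ref{question}.

\begin{corollary}[Characterization of Hilbert space]\label{cor:char}
For a Banach space $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is Hilbertian;
\item[(b)] every separable subspace of $\ell_2(X)$ has an FDD;
\item[(c)] every separable quotient of $\ell_2(X)$ has an FDD;
\item[(d)] every subspace of $\ell_2(X)$ with the MAP has the $\pi$-property.
\end{enumerate}
\end{corollary}

It also follows that no rate of growth in the theorem of Johnson and Szankowski \cite{JSz12} can guarantee an FDD.

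\begin{corollary}\label{cor:slow}
Let $1<\lambda_n\to\infty$. There is a separable reflexive space $Y$ without the $\pi$-property such that $d_n(Y)\leqslant\lambda_n$ for all $n$.
\end{corollary}

\begin{proof}
It suffices to find a non-Hilbertian $X$ with $d_n(\ell_2(X))\leqslant\lambda_n$. By Clarkson's inequalities, the parallelogram law holds in $\ell_2(\ell_p)$ up to a factor tending to $1$ as $p\downarrow2$. By compactness, $d_n(\ell_2(\ell_p))\to1$ for each fixed $n$. Choose $p_i>2$ so that $d_n(\ell_2(\ell_{p_i}))\leqslant\lambda_n$ for the finitely many $n$ with $\lambda_n<2i$. Then choose $X_i=\ell_{p_i}^{s_i}$ at distance between $i$ and $2i$ from Euclidean space. The space $X=(\bigoplus X_i)_{\ell_2}$ is non-Hilbertian, and $d_n(\ell_2(X))\leqslant\sup_id_n(\ell_2(X_i))\leqslant\lambda_n$.
\end{proof}

\begin{remark}[About Theorem~\ref{thm:main}]\label{rem:sharp}
Take $X$ as in the last proof, with $\lambda_n$ growing slowly enough. All subspaces of the reflexive space $\ell_2(X)$ then have the AP by \cite{JSz12}, and hence the MAP. So, in the chain of properties from the Introduction, the $\pi$-property is the last one whose validity in all subspaces of $\ell_2(X)$ forces $X$ to be Hilbertian.
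\demo
\end{remark}

\section{{\bf Subspaces of $c_0$ and $\ell_p$}}

If the outer $\ell_2$-sum is replaced by another one, the remote levels no longer look Hilbertian. Their contribution to the trace of a product has to be estimated separately.

\begin{theorem}[Failure of the $\pi$-property in classical spaces]\label{thm:lp}
Each of the spaces $c_0$ and $\ell_p$, where $1\leqslant p<2$, has a subspace with the BAP and without the $\pi$-property.
\end{theorem}

\begin{proof}
Let $p\in[1,2)\cup\{\infty\}$, where for $p=\infty$ all $\ell_p$-sums are to be read as $c_0$-sums. Run the construction of Section~\ref{sub:construction} in the increasing case, using Proposition~\ref{prop:embedp} (with exponent $1$ if $p=\infty$) in place of Proposition~\ref{prop:embed}. All estimates for $Y$ remain valid, since they use only $\norm{U_jx}^2\approx Q_j(x)$.

Let $Y_p$ be the completion of $V$ in the norm $\norm{(\norm{U_jA_jv})_j}_{\ell_p}$. It is a subspace of $(\bigoplus E_j)_{\ell_p}$, so it embeds into $\ell_p$ or into $c_0$, respectively. By Lemma~\ref{lem:bap}, the $M_r$ have norm $\lesssim1$ on $Y_p$, and $Y_p$ has the BAP. We check the hypotheses of Lemma~\ref{lem:obstruction} for the functionals \eqref{eq:tau}. Fix $r\geqslant4$, $j=6r-5$ and $n_r\leqslant n\leqslant n_{r+1}$, and let $T$ be an operator on $Y_p$ with $\norm T\leqslant1$.

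{\bf Step 1. Near and low levels.} Put $\Pi=M_{r+1}-M_{r-2}$ and $\Pi'=M_{r+2}-M_{r-3}$. Both are multiplications by functions equal to $1$ on $\Lambda_r$, and $\Pi\Pi'=\Pi$. Only boundedly many $A_i$ are non-zero on their ranges, so there the norms of $Y$ and $Y_p$ are uniformly equivalent. Thus $\widehat T=\Pi'T\Pi$ is an operator on $Y$ of norm $\lesssim1$, and
\[
\tau_n(\widehat T)=\tau_n(T),\qquad\tau_n(\widehat T^2)=\tau_n(T\Pi T).
\]
It follows that parts (b) and (c) of Proposition~\ref{prop:rigid} hold on $Y_p$, and that
$|\tau_n(T\Pi T)-\tau_n(T)^2|\lesssim j2^{-j}$.
By \eqref{eq:n}, $\rank M_{r-2}\leqslant2\#\Gamma_n/k_{6r+1}$, so part (c) gives $|\tau_n(TM_{r-2}T)|\lesssim2^{-j}$. It remains to show that
\[
\omega\coloneqq\tau_n\bigl(T(I-M_{r+1})T\bigr)
\]
tends to zero as $r\to\infty$, uniformly in $T$ and $n$.

{\bf Step 2. Factorization of the remote part.} For $s>r$, let $V_s$ be the space of vectors supported on the levels strictly between $n_s$ and $n_{s+2}$, with the norm of $Y$. Only the $A_i$ with $i\in J_s\cup J_{s+1}$ are non-zero on $V_s$. Put $k'=k_{j+1}$. By Lemma~\ref{lem:short},
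\begin{equation}\label{eq:window}
\E\Bigl\lVert\sum_l\eps_lz_l\Bigr\rVert^2\approx\sum_l\norm{z_l}^2\qquad\text{for at most }k'\text{ vectors }z_l\in V_s .
\end{equation}
Let $Z=(\bigoplus_{s>r}V_s)_{\ell_p}$; we denote components by superscripts. Define $\alpha\colon Y_p\to Z$ and $\beta\colon Z\to Y_p$ by
\[
\alpha v=\bigl((M_{s+1}-M_s)v\bigr)_{s>r},\qquad\beta z=\sum_{s>r}z^s .
\]
Each $A_i$ is non-zero on at most two of the spaces $V_s$. Together with Lemma~\ref{lem:bap}, this shows that $\norm\alpha,\norm\beta\lesssim1$. Also $\beta\alpha=I-M_{r+1}$. For $u\in\Gamma_n$ put $z_u=\alpha T(e_u,0)\in Z$ and $f_u=e_u^*T\beta\in Z^*$. Then
\begin{equation}\label{eq:zf}
\omega=\Av_uf_u(z_u),\qquad\norm{z_u}^2\lesssim w_{j+11}\leqslant4^{-j}b_j,\qquad\norm{f_u}^2\lesssim1/a_j .
\end{equation}
Let $\Delta\subset\Gamma_n$ have $k'$ elements. Separating the $\overline m_j$ largest coordinates of $x\in\K^{\Lambda_r}$, we get
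\[
\sum_{u\in\Delta}|x(u)|\leqslant\sqrt{\overline m_j}\,|x|+\sqrt{k'}\bigl(|x|^2-\nu_j(x)\bigr)^{1/2}\leqslant2\bigl(k'Q_j(x)/b_j\bigr)^{1/2},
\]
because $\overline m_j/a_j\leqslant k'/b_j$ by \eqref{eq:k}. Therefore, for all choices of signs,
\begin{equation}\label{eq:flat}
\Bigl\lVert\sum_{u\in\Delta}\pm f_u\Bigr\rVert\lesssim\sqrt{k'/b_j}.
\end{equation}

{\bf Step 3. The case of $c_0$.} Dualizing the upper estimate in \eqref{eq:window} gives $\sum\norm{f_l}^2\lesssim\E\norm{\sum\eps_lf_l}^2$ for any $k'$ functionals on $V_s$. Since $Z^*$ is the $\ell_1$-sum of the spaces $V_s^*$, the inequalities of Minkowski and Kahane yield
\[
\Bigl(\sum_{u\in\Delta}\norm{f_u}^2\Bigr)^{1/2}\leqslant\sum_s\Bigl(\sum_{u\in\Delta}\norm{f_u^s}^2\Bigr)^{1/2}\lesssim\E\Bigl\lVert\sum_{u\in\Delta}\eps_uf_u\Bigr\rVert\lesssim\sqrt{k'/b_j}.
\]
Averaging over $\Delta$ gives $\Av_u\norm{f_u}^2\lesssim1/b_j$. By \eqref{eq:zf}, $|\omega|\lesssim2^{-j}$.

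{\bf Step 4. The case of $\ell_p$.} Let $k=k_j$, let $\xi_k$ be as in \eqref{eq:xi} with $F=\Gamma_n$, and put $c_s^p=\E(\frac1k\sum_{l\leqslant k}\norm{z_{u_l}^s}^2)^{p/2}$. Then
\begin{align*}
\Bigl(\sum_sc_s^p\Bigr)^{1/p}
&\lesssim\bigl(\E\norm{\alpha T(\xi_k,0)}^p\bigr)^{1/p}\quad(\text{by \eqref{eq:window} and Kahane's inequality})\\
&\lesssim\bigl(\E\norm{(\xi_k,0)}_Y^2\bigr)^{1/2}\quad(\text{since $\xi_k$ is supported in $\Lambda_r$})\\
&\lesssim2^{-j}\sqrt{b_j}\quad(\text{by \eqref{eq:scale1}, \eqref{eq:B} and \eqref{eq:quiet}}).
\end{align*}
Apply Lemma~\ref{lem:split} to each of the functions $u\mapsto\norm{z_u^s}$. It splits $z_u=\hat z_u+\check z_u$, component by component, in such a way that
\[
\Av_u\norm{\hat z_u^s}^p\lesssim k^{p/2-1}c_s^p\qquad\text{and}\qquad\Av_u\norm{\check z_u^s}^2\lesssim c_s^2 .
\]
For the first part, \eqref{eq:zf} gives
\[
|\Av_uf_u(\hat z_u)|\lesssim k^{1/2-1/p}\sqrt{b_j/a_j}\lesssim2^{12j}k_j^{1/2-1/p},
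\]
which tends to zero because $k_j\geqslant2^{70j^2}$. For the second part, let $\Delta$ be a uniformly random subset of $\Gamma_n$ with $k'$ elements, independent of the signs. By \eqref{eq:window} and Jensen's inequality,
$\E\norm{\sum_{u\in\Delta}\eps_u\check z_u}^p\lesssim(k')^{p/2}\sum_sc_s^p$.
Using \eqref{eq:flat}, we conclude that
\[
|\Av_uf_u(\check z_u)|=\frac1{k'}\Bigl|\E\Bigl(\sum_{u\in\Delta}\eps_uf_u\Bigr)\Bigl(\sum_{u\in\Delta}\eps_u\check z_u\Bigr)\Bigr|\lesssim2^{-j}.
\]
Thus $\omega\to0$ uniformly in both cases, and Lemma~\ref{lem:obstruction} applies.
\end{proof}

\begin{remark}[About Theorem~\ref{thm:lp}]
For $1<p<2$ the space $Y_p$ is reflexive. So, for every $2<q<\infty$, Lemma~\ref{lem:obstruction} also gives a quotient of $\ell_q$ with the MAP and without the $\pi$-property.
\demo
\end{remark}

\section{{\bf Open ends}}

\subsection{Subspaces of $\ell_q$ with $q>2$}
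For $2<q<\infty$ we obtained quotients of $\ell_q$ and subspaces of $\ell_2(\ell_q)$, but not subspaces of $\ell_q$ itself. Does $\ell_q$ have a subspace with the BAP and without the $\pi$-property? Our argument does not apply, because we have no counterpart of Proposition~\ref{prop:embedp} in this range.

\end{document}
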